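# The Global Centre-Stable Manifold for the Cubic Focusing Schrödinger Equation in Three Dimensions

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the equation
$$i\partial_t\psi+\Delta\psi+|\psi|^2\psi=0\tag{0.1}$$
in $\mathbb R^3$ and the set $\mathcal N$ of all $H^{1/2}$ data that evolve into one ground state soliton plus free radiation. No symmetry is assumed and the radiation may be arbitrarily large.

Through every point of $\mathcal N$ passes a $C^\infty$ hypersurface contained in $\mathcal N$, and nearby data on one side of it scatter to zero. In $H^1$, nearby data on the other side blow up in finite time. As a consequence, the Nakanishi–Schlag classification of solutions slightly above the ground state energy holds without radial symmetry.

The regularity cannot be raised to real analyticity: contrary to an earlier claim, the centre-stable manifold is not analytic.

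# 1. Introduction

## 1.1 Main result

Let $\phi$ be the positive radial solution of $-\Delta\phi+\phi=\phi^3$. Set
$$\phi_{\alpha,\xi}(x)=e^{i\xi\cdot x}\alpha\phi(\alpha x),\qquad hf=e^{i\Gamma}f(\cdot-y)\ \text{ for } h=(\Gamma,y),\qquad \mathcal O=\{h\phi\}.$$
Let $\mathcal N$ be the set of data $\psi(0)\in H^{1/2}$ whose solution exists for all $t\ge0$ and satisfies
$$\psi(t)=h(t)\phi_{\alpha,\xi}+e^{it\Delta}\psi_++o_{H^{1/2}}(1),\qquad t\to\infty,\tag{1.1}$$
for some $\alpha>0$, $\xi\in\mathbb R^3$, $\psi_+\in H^{1/2}$ and some path $h(t)$. A solution *scatters* if (1.1) holds without the soliton term.

**Theorem 1.1 (Main result).** *Every $\psi_0\in\mathcal N$ has a neighborhood $\mathcal U\subset H^{1/2}$ and a $C^\infty$ function $G:\mathcal U\to\mathbb R$, with $G(\psi_0)=0$ and $dG\ne0$, such that the following hold for $\psi(0)\in\mathcal U$.*

1. *If $G(\psi(0))=0$, then $\psi(0)\in\mathcal N$.*
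2. *If $G(\psi(0))<0$, then $\psi$ scatters.*
3. *If $\psi(0)\to\psi_0$ within $\{G>0\}$, then $\sup_{t\ge0}\|\psi(t)\|_3\to\infty$, the supremum being over the lifespan.*
4. *If $\psi_0\in H^1$, then all data with $G>0$ in some $H^1$ neighborhood of $\psi_0$ blow up in finite positive time.*

*In particular, $\mathcal N\cap H^1$ is an embedded, flow-invariant $C^\infty$ hypersurface of $H^1$. Near each of its points it separates scattering from finite time blow-up.*

Write $M=\|\psi\|_2^2$, $E=\frac12\|\nabla\psi\|_2^2-\frac14\|\psi\|_4^4$ and $P=\operatorname{Im}\int\bar\psi\nabla\psi$.

**Theorem 1.2.** *There is $\epsilon>0$ such that every $H^1$ solution with*
$$M(\psi)E(\psi)-\tfrac12|P(\psi)|^2<M(\phi)E(\phi)+\epsilon\tag{1.2}$$
*either scatters, or blows up in finite positive time, or starts on $\mathcal N$.*

The same alternative holds backward in time. Thus (1.2) splits into nine sets, each nonempty by the radial examples of [17].

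**Theorem 1.3.** *The hypersurface $\mathcal N\cap H^1$ is not real-analytic in any neighborhood of $\phi$.*

Two things are not proved here. First, we do not obtain finite time blow-up for data of infinite energy; for those we have only part 3. Second, we construct the manifold in $H^{1/2}$, the largest subspace of $\dot H^{1/2}$ preserved by Galilean boosts, and not for data of infinite mass. The scattering statement does extend to $\dot H^{1/2}$; see Corollary 2.4.

## 1.2 Background and history of the problem

Schlag [19] constructed a codimension-one manifold of asymptotically stable solutions near $\phi$ in $H^1\cap W^{1,1}$. Beceanu obtained centre-stable manifolds in a weighted space [2] and then in $\dot H^{1/2}$ [3, 4]. These results require small radiation and do not determine the fate of data off the manifold. The thesis [3] asks for the global object of which the local manifold is a piece. At finite mass, Theorem 1.1 identifies it as $\mathcal N$.

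The manifold is stated in [3, 4] to be real-analytic, and Theorem 1.3 shows that this cannot hold. The argument in [3] uses that $\phi$ is entire of exponential type. That would force the nonzero analytic function $\hat\phi$ to have compact support.

Duyckaerts and Roudenko [7] classified the solutions at the energy of $\phi$, assuming radial symmetry or finite variance for blow-up. Nakanishi and Schlag [17] proved Theorem 1.2 for radial data. They also proved the threshold property of the manifold in that setting, where the radiation is small in $H^1$. For the energy-critical wave equation, Krieger, Nakanishi and Schlag [12] extended the centre-stable manifold to large radiation.

Finite time blow-up without symmetry or finite variance was recently proved by Yang [20] strictly below the energy of $\phi$; see also Liu and Yang [14]. That theorem does not apply to the data in part 4, whose energy may be arbitrarily large.

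We borrow several ideas. The modulation argument and the treatment of time-dependent first-order terms follow [19, 3]. Cones and graph transforms are classical; see [1, 18]. Excluding a return to the solitons by a virial estimate is the one-pass strategy of [17]. The solution-dependent virial weights of Section 2.5 are adapted from [20].

The new points are a chart for the manifold in a norm that only sees future dispersion, a virial estimate that is insensitive to large radiation and stays accurate near the solitons, and the obstruction to analyticity.

## 1.3 Setting and notations

We write $\langle f,g\rangle=\operatorname{Re}\int f\bar g$, and operators are real-linear. Set
$$S=L^2_tL^6_x\cap L^{8/3}_tL^4_x,\qquad S^*=L^2_tL^{6/5}_x+L^{8/5}_tL^{4/3}_x,\qquad Z=S\cap L^8_tL^4_x,$$
$$\|f\|_D=\|e^{it\Delta}f\|_{Z(0,\infty)}\lesssim\|f\|_{H^{1/2}},\qquad \|f\|_{D_0}=\|e^{it\Delta}f\|_{L^8((0,\infty);L^4)}\lesssim\|f\|_{\dot H^{1/2}}.$$
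Both norms are invariant under $h$ and under boosts, and a fixed rescaling changes them by bounded factors. For $f\in H^{1/2}$ of any size, $\|e^{it\Delta}f\|_D\to0$ as $t\to\infty$. Since $\langle f,\chi\rangle=\int_0^1\langle e^{it\Delta}f,e^{it\Delta}\chi\rangle\,dt$, we have
$$|\langle f,\chi\rangle|\le C_\chi\|f\|_{D_0}\quad\text{for Schwartz }\chi.\tag{1.3}$$

Suppose $\partial_tr=i\Delta r+F$ on $[0,T]$, and extend $F$ by zero. The dispersive estimate, the Hardy–Littlewood–Sobolev inequality and the Strichartz estimates [10] give
$$\begin{aligned}\|r\|_{L^8L^4}+\|r(T)\|_{D_0}&\lesssim\|r(0)\|_{D_0}+\|F\|_{L^{8/3}L^{4/3}},\\ \|r\|_Z+\|r(T)\|_D&\lesssim\|r(0)\|_D+\|F\|_{L^{8/3}L^{4/3}}+\|F\|_{S^*}.\end{aligned}\tag{1.4}$$

We use the standard local theory [5]. A solution in $\dot H^{1/2}$, $H^{1/2}$, $H^1$ or the Schwartz class persists in that space as long as its $L^8L^4$ norm is finite. It scatters if this norm is finite on $[0,\infty)$. The flow $\Upsilon_t$ is a smooth diffeomorphism between open subsets of $H^{1/2}$, and likewise of $H^1$.

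Iterating (1.4) on subintervals gives *stability*: if a solution has finite $L^8L^4$ norm on an interval, then $D_0$-small changes of its initial data produce changes that are small in $L^8L^4$, and in $D_0$ at each later time of the interval.

## 1.4 Spectrum of the Hamiltonian and known results

The linearization of (0.1) at $e^{it}\phi$ is generated by
$$A=A_0+V,\qquad A_0=i(\Delta-1),\qquad Vr=i\phi^2(2r+\bar r).$$
We use the following facts.

**(F1)** The discrete spectrum of $A$ consists of $0$ and two simple eigenvalues $\pm\sigma$, $\sigma>0$. The eigenfunctions $Y_+$ and $Y_-=\bar Y_+$ are radial, Schwartz and exponentially decaying. The generalized kernel is spanned by $i\phi$, $\partial_j\phi$, $\phi+x\cdot\nabla\phi$ and $ix_j\phi$, and $A^2$ vanishes on it. With $\Pi_d$ the projection on these ten modes and $\Pi_c=1-\Pi_d$,
$$\|e^{tA}\Pi_c\|_{2\to2}\lesssim1,\qquad\|e^{tA}\Pi_c\|_{1\to\infty}\lesssim|t|^{-3/2}.\tag{1.5}$$
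This is proved in [19, 9] under spectral hypotheses, namely the gap property and the absence of embedded eigenvalues. These have since been verified [6, 15, 13, 11].

Let $\ell_\pm(f)=\langle if,Y_\mp\rangle/\langle iY_\pm,Y_\mp\rangle$ be the coefficient of $Y_\pm$ in $f$, and set $\Pi f=f-\ell_+(f)Y_+$.

**(F2)** For a suitable sign of $Y_+$, there are radial solutions $U^\pm$ with the mass and energy of $\phi$ such that
$$\|e^{-is}U^\pm(s)-\phi\mp e^{\sigma s}Y_+\|_{H^1}\lesssim e^{2\sigma s},\qquad s\to-\infty.\tag{1.6}$$
The solution $U^-$ scatters. The solution $U^+$ satisfies $\|\nabla U^+\|_2>\|\nabla\phi\|_2$ at all times and blows up in finite time [7, Theorem 2 and Proposition 3.1, with time reversed]. Its $L^3$ norm tends to infinity at the blow-up time [16].

**(F3)** If $\|v\|_2$, $\|v\|_4$ and $\|\nabla v\|_2$ are close to their values at $\phi$, then $v$ is $H^1$-close to $\mathcal O$. The Hessian of $E+M/2$ at $\phi$ is $H^1$-coercive on $\{i\phi,\partial_j\phi,\Delta\phi\}^\perp$. Also $\|\nabla\phi\|_2^2=6E(\phi)$. See [7, Section 2].

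**(F4)** A forward global $H^1$ solution with $\sup_tM(\psi)\|\psi(t)\|_4^4<M(\phi)\|\phi\|_4^4$ scatters [8, Section 3].

## 1.5 Linear results

The next two statements are proved in Section 3. The first is a version of the time-dependent estimate of [3].

**Proposition 1.4.** *There is $c>0$ with the following property. Let $\beta=(\beta_0,\beta'):[0,T]\to\mathbb R\times\mathbb R^3$ be integrable, with $|\int_s^t\beta|\le c\langle t-s\rangle$. If $r\in S$ solves $\partial_tr=Ar+i\beta_0r+\beta'\cdot\nabla r+F$, then, uniformly in $T$,*
$$\|r\|_S\lesssim\|e^{it\Delta}r(0)\|_S+\|F\|_{S^*}+\|\Pi_dr\|_{L^2_tL^2_x}.$$

**Lemma 1.5.** *In each of the norms $D$ and $D_0$, $\|e^{tA}\Pi f\|\lesssim\langle t\rangle^3\|f\|$ for $t\ge0$.*

# 2. The Nonlinear Result

## 2.1 Deriving the linearized equation

Let $d(\psi)=\inf_h\|h^{-1}\psi-\phi\|_D$. For $q=\phi_{\alpha,\xi}$, let $\mathcal T_q$ be the span of $iq$, $\partial_jq$, $\partial_\alpha q$ and $\partial_{\xi_j}q$. The form $\langle i\cdot,\cdot\rangle$ is nondegenerate on $\mathcal T_\phi$. By (1.3) and the implicit function theorem, if $d(\psi)$ is small there is a unique decomposition
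$$\psi=h(q+r),\qquad\langle ir,\chi\rangle=0\ \ (\chi\in\mathcal T_q),\qquad|\alpha-1|+|\xi|+\|r\|_D\lesssim d(\psi).\tag{2.1}$$
Put $b_\pm=\ell_\pm(r)$. Since $\ell_+$ vanishes on $\mathcal T_\phi$, we have $b_+=\ell_+(f)+O(\|f\|_D^2)$ when $\psi=\phi+f$.

Along a solution the parameters are $C^1$. Set
$$\mathbf m=(\dot\Gamma-\alpha^2-|\xi|^2,\ \dot y-2\xi,\ \dot\alpha,\ \dot\xi),$$
$$V_qr=i(2|q|^2r+q^2\bar r),\qquad N_q(r)=i(2q|r|^2+\bar qr^2+|r|^2r).$$
From $\Delta q+|q|^2q=(\alpha^2+|\xi|^2)q+2i\xi\cdot\nabla q$ we get
$$\begin{aligned}\partial_tr&=Ar+i(1-\dot\Gamma)r+\dot y\cdot\nabla r+F,\\ F&=(V_q-V)r+N_q(r)-i\mathbf m_1q+\mathbf m_2\cdot\nabla q-\dot\alpha\,\partial_\alpha q-\dot\xi\cdot\partial_\xi q.\end{aligned}\tag{2.2}$$
Equivalently, $\partial_t(hr)=i\Delta(hr)+h(Vr+F)$.

Up to terms with a factor $\mathbf m$, the linear part of (2.2) is $i\Delta-i(\alpha^2+|\xi|^2)+2\xi\cdot\nabla+V_q$. This operator is conjugate to $\alpha^2A$ and preserves the orthogonality in (2.1). Differentiating that condition and absorbing the terms of size $|\mathbf m|\,\|r\|_D$ gives
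$$|\mathbf m|\lesssim\min(\|r\|_4,\|r\|_6)^2+\|r\|_4^3.\tag{2.3}$$

## 2.2 Stability

**Proposition 2.1.** *There is $C_0$ such that the following holds for all small $\delta_0>0$. Let $\psi$ be an $H^{1/2}$ solution with $d(\psi(t))\le\delta_0$ on $[0,T]$, and let $\epsilon=d(\psi(0))$. Then*
$$\|r\|_{Z(0,T)}+d(\psi(T))\le C_0(\epsilon+|b_+(T)|),\tag{2.4}$$
$$|b_+(t)-e^{\sigma(t-T)}b_+(T)|\le C_0\delta_0(\epsilon+|b_+(T)|),\qquad0\le t\le T.\tag{2.5}$$
*If $\psi(0)\in H^\nu$ with $\nu\in\{1/2,1\}$, then $\|\psi(t)\|_{H^\nu}\lesssim1+\|\psi(0)\|_{H^\nu}$ on $[0,T]$.*

*If the hypothesis holds for all $T$, we call $\psi$ trapped. In that case $\sup_td(\psi(t))\lesssim\epsilon$ and $|b_+(0)|\le C_0\delta_0\epsilon$, and (1.1) holds in $H^\nu$.*

*Proof.* Let $\zeta=\|r\|_{Z(0,T)}$ and assume at first that $\zeta\le\delta_0^{1/2}$. The norm $Z$ controls $L^p_tL^4_x$ for $8/3\le p\le8$. Hence (2.3) and Hölder's inequality give
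$$\|\mathbf m\|_{L^1\cap L^{8/3}}\lesssim\zeta^2,\qquad\|F\|_{S^*}+\|F\|_{L^{8/3}L^{4/3}}\lesssim\delta_0\zeta+\zeta^2.$$
Since $|1-\dot\Gamma|+|\dot y|\lesssim\delta_0+|\mathbf m|$, Proposition 1.4 applies to (2.2).

By (2.1), the component of $r$ in the generalized kernel is $O(\delta_0\|r\|_6)$. Applying $\ell_\pm$ to (2.2), we find $\dot b_\pm=\pm\sigma b_\pm+f_\pm$ with $\|f_\pm\|_{L^2}\lesssim\delta_0\zeta+\zeta^2$. Solve for $b_-$ forward from $0$ and for $b_+$ backward from $T$. This gives
$$\|\Pi_dr\|_{L^2L^2}\lesssim\epsilon+|b_+(T)|+\delta_0\zeta+\zeta^2.$$
By Proposition 1.4, $\|r\|_S$ obeys the same bound.

Now apply (1.4) to $hr$, estimating $Vr$ by $\|r\|_S$. The same bound follows for $\zeta+\|r(T)\|_D$. As $\epsilon+|b_+|\lesssim\delta_0$, continuity in $T$ removes the assumption on $\zeta$ and yields $\zeta\lesssim\epsilon+|b_+(T)|$. Since $|\alpha-1|+|\xi|\lesssim\epsilon+\zeta^2$, we obtain (2.4). The equation for $b_+$ gives (2.5).

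Next, $\tilde r=\langle\nabla\rangle^\nu r$ solves (2.2) with forcing $\langle\nabla\rangle^\nu F+[\langle\nabla\rangle^\nu,V]r$. The commutator has order at most zero and decays rapidly in $x$, so it maps $L^6$ to $L^{6/5}$. Also $\|\Pi_d\tilde r\|_2\lesssim\|r\|_6$. The fractional Leibniz rule, with $\|r\|_{L^4L^4}+\|r\|_{L^8L^4}\lesssim\delta_0$, gives
$$\|\langle\nabla\rangle^\nu F\|_{S^*}\lesssim\delta_0\|\tilde r\|_S+\delta_0.$$
By Proposition 1.4, $\|\tilde r\|_S\lesssim\|r(0)\|_{H^\nu}+\delta_0$. The same then holds for $\|\langle\nabla\rangle^\nu(Vr+F)\|_{S^*}$, and the $H^\nu$ bound follows.

If $\psi$ is trapped, then $b_+\in L^2(0,\infty)$. Letting $T\to\infty$ along a sequence with $b_+(T)\to0$ in (2.5), and then using (2.4), gives the stated bounds. Finally, $\alpha$ and $\xi$ converge because $\mathbf m\in L^1$, and $hr$ scatters in $H^\nu$ by the bound on $Vr+F$. ∎

Fix such a $\delta_0$, with $C_0\delta_0$ small. By (2.4), a solution cannot cease to exist while $d(\psi(t))\le\delta_0$.

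## 2.3 The centre-stable manifold

Consider the open subset of $H^{1/2}$
$$\mathcal B_\epsilon=\{\phi+z+\lambda Y_+:\ \ell_+(z)=0,\ \|z\|_D<\epsilon,\ |\lambda|<\epsilon\}.$$
It contains $\phi+\Pi e^{it\Delta}f$ for every $f\in H^{1/2}$ and all large $t$, so it is unbounded in $H^{1/2}$.

**Proposition 2.2.** *For every $k\ge1$ and all small $\epsilon$, depending on $k$, the trapped data in $\mathcal B_\epsilon$ form a graph $\lambda=g(z)$ over $\{\|z\|_D<\epsilon\}$. The function $g$ is $1$-Lipschitz and $C^k$ with respect to $\|\cdot\|_D$.*

*Proof. Step 1: existence.* Let $b_0=\delta_0/(4C_0)$ and $\epsilon\ll b_0$. By (2.4), $d(\psi(t))<\delta_0$ as long as $|b_+|\le2b_0$.

Fix $z$. Let $I_\pm$ be the set of $\lambda\in[-\epsilon,\epsilon]$ such that, for some $T$, $|b_+|<2b_0$ on $[0,T]$ and $\pm b_+(T)>b_0$. These sets are relatively open by continuous dependence and disjoint by (2.5). Any other $\lambda$ gives a trapped solution.

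For $\lambda=\pm\epsilon$ we have $b_+(0)=\pm\epsilon+O(\epsilon^2)$. Such a solution is not trapped, and (2.5) with $t=0$ prevents $b_+$ from vanishing. Hence $\pm\epsilon\in I_\pm$. By connectedness, some $\lambda\in(-\epsilon,\epsilon)$ is trapped.

*Step 2: cones.* In this step and the next, $\|\cdot\|$ may be either $\|\cdot\|_D$ on $H^{1/2}$ or $\|\cdot\|_{D_0}$ on $\dot H^{1/2}$. Call a global solution *$\epsilon$-close* if $\|\psi(0)-\phi\|\le\epsilon$ and $\psi(t)$ stays within $\epsilon$ of $\mathcal O$ for $t\ge0$. Trapped solutions starting in $\mathcal B_\epsilon$ are $C\epsilon$-close.

Fix $\tau\ge1$. By (1.4) and contraction on short intervals, the maps $f\mapsto e^{-it}\Upsilon_t(\phi+f)-\phi$, $0\le t\le\tau$, are defined on a ball for $\|\cdot\|$. They have bounded derivatives of every order there, and derivative $e^{tA}$ at $0$.

Given an $\epsilon$-close $\psi$, choose $h_n$ realizing the distance from $\psi(n\tau)$ to $\mathcal O$ up to a factor $2$, except that $h_0$ is the identity. Set
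$$F_n(f)=h_{n+1}^{-1}\big[\Upsilon_\tau(\psi(n\tau)+h_nf)-\psi((n+1)\tau)\big].$$
The isometry $h'=h_{n+1}^{-1}h_ne^{i\tau}$ moves $\phi$ by $O(\epsilon)$, so its parameters are $O(\epsilon)$. Hence $h'Y_+=Y_++O(\epsilon)$ and $\ell_+h'=\ell_++O(\epsilon)$. Moreover, $DF_n(f)=h'e^{\tau A}+O(\epsilon+\|f\|)$.

Write $f=z+\lambda Y_+$ and $F_n=(F_n^z,F_n^\lambda)$. By Lemma 1.5, on $\{\|z\|,|\lambda|\le\kappa\}$ with $\kappa$ small,
$$\|\partial_zF_n^z\|\le\Theta-1,\qquad\|\partial_\lambda F_n^z\|+\|\partial_zF_n^\lambda\|+|\partial_\lambda F_n^\lambda-e^{\sigma\tau}|\le C_\tau(\epsilon+\kappa),\tag{2.6}$$
where $\Theta=C\tau^3\ge2$. Choose $\tau$ so that $\Lambda:=e^{\sigma\tau}/2\ge\Theta^{k+1}$.

Suppose $C_\tau(\epsilon+\kappa)\le\vartheta\le1$, and the difference of two points lies in the cone $\|z\|\le\vartheta|\lambda|$. By (2.6), the difference of their images lies in the same cone. Its $\lambda$ component keeps its sign and grows by at least the factor $\Lambda$.

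*Step 3: uniqueness.* Let $\tilde\psi$ be another $\epsilon$-close solution, and put $f_n=h_n^{-1}(\tilde\psi-\psi)(n\tau)$. Then $f_n=h\phi-\phi+O(\epsilon)$ for some $h$. Since $\ell_+$ vanishes on the tangent space of $\mathcal O$ at $\phi$,
$$|\ell_+(f_n)|\lesssim\|f_n\|^2+\epsilon.$$
A small nonzero $f_n$ in the cone with $\vartheta=1$ would grow until $|\ell_+(f_n)|\sim\|f_n\|\sim_\tau\kappa$. This is impossible if $\epsilon\ll\kappa\ll1$. So the difference never enters the cone, and the trapped set is a $1$-Lipschitz graph.

*Step 4: smoothness.* Centre the coordinates at any point of the graph, and let $\psi$ be the corresponding solution. Given $N$, put $g_N=0$. For $n=N-1,\dots,0$, define $g_n$ on $\|z\|\le\kappa\Theta^{n-N}$ by
$$F_n^\lambda(z,g_n(z))=g_{n+1}\big(F_n^z(z,g_n(z))\big).\tag{2.7}$$

If $g_{n+1}$ is $1$-Lipschitz and vanishes at $0$, then (2.6) shows that the difference of the two sides has $\lambda$-derivative at least $3\Lambda/2$. So (2.7) has a unique solution with $|g_n(z)|\le\|z\|$, and it is $1$-Lipschitz. Differentiating (2.7) gives, for $2\le j\le k+1$,
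$$\sup\|D^jg_n\|\le\frac{2\Theta^j}{3\Lambda}\sup\|D^jg_{n+1}\|+C_j,$$
where $C_j$ depends only on bounds for lower derivatives. By induction, the derivatives of $g_0$ up to order $k+1$ are bounded uniformly in $N$.

Let $\|z\|\le\rho:=\kappa\Theta^{-N}$. By Step 3, the orbit of $(z,g(z))$ satisfies $|\lambda_n|\le\|z_n\|\le\Theta^n\|z\|$ for $n\le N$. So does the orbit of $(z,g_0(z))$. Their initial difference is vertical, so Step 2 gives
$$|g(z)-g_0(z)|\le2\kappa\Lambda^{-N}\lesssim\rho^{k+1}.$$

Thus on every small ball, of radius $\rho$, the function $g$ is within $C\rho^{k+1}$ of a polynomial of degree $k$. Polynomials for comparable radii and nearby centres differ by $O(\rho^{k+1})$. Their coefficients therefore converge as $\rho\to0$ to Lipschitz maps, which are the derivatives of $g$. This is Campanato's criterion, and it gives $g\in C^k$. ∎

## 2.4 Leaving the manifold and scattering

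**Proposition 2.3.** *In either norm there is $s_0$ such that the following holds for small $\epsilon$. Let $\psi$ be $\epsilon$-close, and let $\tilde\psi(0)=\psi(0)+\lambda Y_+$ with $0<\pm\lambda\le\epsilon^{1/2}$. Then there are $h$, $T$ and $s_*$, with $e^{\sigma s_*}\sim\epsilon^{1/2}$ and $T+s_*\ge0$, such that*
$$\|h^{-1}\tilde\psi(T+s)-U^\pm(s)\|\lesssim\epsilon^{1/4},\qquad s_*\le s\le s_0.\tag{2.8}$$
*Moreover, $\tilde\psi$ stays within $\delta_0$ of $\mathcal O$ on $[0,T+s_0]$.*

*Proof.* Fix $\tau$ as in Step 2, so large that also $\|e^{\tau A}\|\le\frac12e^{3\sigma\tau/2}$. Use the cone with $\kappa$ and $\vartheta$ both of size $\epsilon^{1/2}$. At the first step $n$ with $|\lambda_n|\ge\epsilon^{1/2}$, we have
$$h_n^{-1}\tilde\psi(n\tau)=\phi+\lambda_nY_++O(\epsilon),\qquad\pm\lambda_n\sim\epsilon^{1/2}.$$
Define $s_*$ by $e^{\sigma s_*}=|\lambda_n|$. By (1.6), the right-hand side equals $e^{-is_*}U^\pm(s_*)+O(\epsilon)$.

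On a small fixed ball around $\phi$, the map $e^{-i\tau}\Upsilon_\tau$ has Lipschitz constant $e^{3\sigma\tau/2}$. Choose $s_0$ so that $e^{-is}U^\pm(s)$ lies well inside this ball, and well within $\delta_0$ of $\phi$, for $s\le s_0$. Up to $s=s_0$, the two solutions then differ by at most $C\epsilon e^{3\sigma(s_0-s_*)/2}\lesssim\epsilon^{1/4}$. ∎

Since $U^-$ scatters, stability gives the following.

**Corollary 2.4.** *For small $\epsilon$ and $\lambda<0$, the solution $\tilde\psi$ of Proposition 2.3 scatters. This applies in particular to every $\dot H^{1/2}$ solution $\psi$ that starts near $\phi$ and stays near $\mathcal O$ in $\dot H^{1/2}$, as do those of [3, 4].*

*Proof of Theorem 1.1, parts 1–3.* Let $\psi$ be the solution with data $\psi_0$. After a boost and a rescaling, $(\alpha,\xi)=(1,0)$ in (1.1), so $d(\psi(t))\to0$. Thus $\psi$ is trapped from some time $t_0$ on, and $h^{-1}\psi(t_0)\in\mathcal B_\epsilon$ for some $h$. On the preimage $\mathcal U$ of $\mathcal B_\epsilon$ under $h^{-1}\Upsilon_{t_0}$, set $G=\lambda-g(z)$. Proposition 2.1 gives part 1 and Corollary 2.4 gives part 2.

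To see that $G\in C^\infty$, take $\psi_1\in\{G=0\}$ and any $k$. Since $\psi_1\in\mathcal N$, the same construction, with $\epsilon$ as small as we like, yields a $C^k$ hypersurface through $\psi_1$. Solutions starting on it near $\psi_1$ first follow the solution from $\psi_1$, and then stay near the translates and phase rotations of its limiting soliton. Hence they are trapped in the original chart. A $C^k$ hypersurface contained in the $C^1$ hypersurface $\{G=0\}$ is an open piece of it, so $g$ is $C^k$.

From now on take $t_0=0$ and $h$ the identity. Let $\psi_n(0)\to\psi_0$ in $H^\nu$ with $G(\psi_n(0))>0$. Let $\psi_n'$ be the trapped solution on the same vertical line. Choose multiples $t_n\to\infty$ of $\tau$ so slowly that $\psi_n-\psi$ and $\psi_n'-\psi$ tend to zero in $H^\nu$ uniformly on $[0,t_n]$.

In the frames of $\psi$, the difference $\psi_n-\psi_n'$ stays in the cone with $\vartheta=1/2$ and has $\lambda>0$. At time $t_n$ both solutions lie, in the corresponding frame, in $\mathcal B_{\epsilon_n}$ with $\epsilon_n\to0$. The second lies on the $1$-Lipschitz graph, so the first lies above it.

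Apply Proposition 2.3 from time $t_n$. We obtain $T_n$ and $h_n$ such that $d(\psi_n(t))\le\delta_0$ on $[t_n,T_n+s_0]$ and, for every fixed $s_1<s_0$ and large $n$,
$$T_n+s_1\ge t_n,\qquad\sup_{s_1\le s\le s_0}\|h_n^{-1}\psi_n(T_n+s)-U^+(s)\|_D\to0.\tag{2.9}$$
By stability and (1.3), $h_n^{-1}\psi_n(T_n+s)\to U^+(s)$ in distributions for every $s$ in the lifespan of $U^+$. Part 3 follows from (F2) and weak lower semicontinuity of the $L^3$ norm. ∎

## 2.5 A localized virial estimate

The concave majorants, the maximal function $\mu$, the logarithmic average and the method of bounding $\mu'$ below come from Yang [20]. We arrange them so that the weight has support of bounded measure and the derivative error is confined to planes of low mass. Both features are needed in Section 2.6.

For $j=1,2,3$, write $x=(x_j,x')$ and
$$m_j=\int|\psi|^2\,dx',\qquad e_j=\int|\partial_j\psi|^2\,dx'.$$

**Proposition 2.5.** *Let $L\ge1$, $\theta_1>0$ and $\theta_0=e^{-L}\theta_1$. Let $\psi$ be a Schwartz solution of mass $M>0$. At each time there are sets $\Omega_j\subset\mathbb R$ with $|\Omega_j|\le M/\theta_0$, and functions $a_j$ supported in $\Omega_j$ with $|a_j'|\le M/\theta_0$ and $|a_j''|\le C$, such that*
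$$J=2\sum_j\int a_j'(x_j)\operatorname{Im}(\bar\psi\,\partial_j\psi)\,dx$$
*satisfies*
$$\Big|\int_{t_1}^{t_2}J\,dt\Big|\le\frac{M^3}{\theta_0^2},\qquad J(t_2)-J(t_1)\le\int_{t_1}^{t_2}\bar R\,dt.$$
*Here $\bar R$ is any continuous majorant on $[t_1,t_2]$ of*
$$R=8\sum_j\int_{\Omega_j}e_j-6\|\psi\|_4^4+C\theta_1\|\nabla\psi\|_2^2+\frac CL\sum_j\int_{\Omega_j\cap\{m_j\le\theta_1\}}e_j,\tag{2.10}$$
*and $C$ is absolute.*

*Proof.* Fix $j$, drop it from the notation, and let $x\in\mathbb R$. Choose $\Psi$ with $\Psi''=m$, and set $\Psi_\theta=\Psi-\theta x^2/2$. Let $W_\theta\ge0$ be the least concave majorant of $\Psi_\theta$ minus $\Psi_\theta$. Define
$$\mu(x)=\sup_{z\ne x}\frac{2(\Psi(z)-\Psi(x)-\Psi'(x)(z-x))}{(z-x)^2}=\sup_{u\in\mathbb R}\ 2\int_0^1(1-s)\,m(x+su)\,ds.$$
Then $\mu\ge m$, and $\mu$ is Lipschitz and tends to zero at infinity.

We have $W_\theta(x)=0$ exactly when the tangent to $\Psi_\theta$ at $x$ lies above the graph. Hence $\{W_\theta>0\}=\{\mu>\theta\}$. On each component $I=(x_-,x_+)$ of this set, the majorant is affine and tangent at both ends. Therefore
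$$W_\theta''=(\theta-m)\mathbf 1_{\{\mu>\theta\}},\qquad\int_Im=\theta|I|,\qquad|\{\mu>\theta\}|\le M/\theta.$$
Set $\Omega=\{\mu\ge\theta_0\}$.

*The weight.* Let $a_\theta=(x-x_-)(x-x_+)$ on each $I$, and $a_\theta=0$ elsewhere. The Dirichlet Green function $\mathcal G_I$ of $-\partial_x^2$ satisfies $\int_I\mathcal G_I(x,y)\,dy=-a_\theta(x)/2$.

A concave majorant lies above every chord. So for any other density $\tilde m$ and level $\tilde\theta$,
$$\tilde W_{\tilde\theta}(x)\ge\int_I\mathcal G_I(x,y)(\tilde m(y)-\tilde\theta)\,dy,\qquad x\in I,$$
with equality when $(\tilde m,\tilde\theta)=(m,\theta)$. Varying $\tilde\theta$ shows that $a_\theta(x)/2$ is a subgradient of $\theta\mapsto W_\theta(x)$, and hence its derivative almost everywhere. Varying $\tilde m$ gives
$$-2\int\tilde W_\theta\le-2\int W_\theta+\int a_\theta(\tilde m-m).$$
Also $0\le2\int W_\theta=\int|a_\theta|(m-\theta)\le M^3/(4\theta^2)$.

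Let $\Phi$ increase smoothly from $0$ at $\theta_0$ to $1$ at $\theta_1$, and be constant outside $[\theta_0,\theta_1]$, with $\theta\Phi'+\theta^2|\Phi''|\le C/L$. Set
$$\mathcal V(m)=-2\iint\Phi'(\theta)W_\theta\,dx\,d\theta,\qquad a=\int\Phi'(\theta)a_\theta\,d\theta=-2\int\Phi''(\theta)W_\theta\,d\theta.$$
Then $-M^3/(4\theta_0^2)\le\mathcal V\le0$ and $\mathcal V(\tilde m)\le\mathcal V(m)+\int a(\tilde m-m)$. The formula for $W_\theta''$ gives
$$a''=2\Phi(\mu)-2\Phi'(\mu)(\mu-m),\qquad a'''=2\Phi'(\mu)m'-2\Phi''(\mu)(\mu-m)\mu'.\tag{2.11}$$
The stated bounds on $a$ follow. Moreover, $a''\le2\cdot\mathbf 1_\Omega$, and $a''=2$ on $\{m\ge\theta_1\}$.

*The derivative error.* Let $\Omega'=\Omega\cap\{m\le\theta_1\}$, and let $\mathsf M$ be the Hardy–Littlewood maximal operator. We claim that, almost everywhere on $\{\theta_0<\mu<\theta_1\}$,
$$|\mu'|/\sqrt\mu\le4\,\mathsf M(\mathbf 1_{\Omega'}\sqrt e).\tag{2.12}$$
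Where $\mu=m$, this follows from $\mu'=m'$ and $|(\sqrt m)'|\le\sqrt e$.

Where $\mu(x)>m(x)$, the supremum is attained at some $z\ne x$. Differentiating with $z$ fixed gives $\mu'(x)=2(\mu-m)(x)/(z-x)$. The tangent to $\Psi_{\mu(x)}$ at $x$ lies above the graph and meets it again at $z$. Hence, for $\theta<\mu(x)$, the function $\Psi_\theta$ lies strictly below its chord between $x$ and $z$. This interval is therefore contained in $\Omega$.

Since $\mu(x)$ is an average of $m$ over the interval, there is a first point $y$, going from $x$ to $z$, with $m(y)=\mu(x)$. The segment from $x$ to $y$ lies in $\Omega'$, and
$$\frac{|\mu'(x)|}{\sqrt{\mu(x)}}\le\frac{4(\sqrt{m(y)}-\sqrt{m(x)})}{|z-x|}\le\frac4{|z-x|}\Big|\int_x^y\sqrt e\,\Big|.$$
This proves (2.12). Together with (2.11), $m'^2\le4me$ and the $L^2$ bound for $\mathsf M$, it gives
$$\int|a'''m'|\le\frac CL\int_{\Omega'}e.$$

*Time dependence.* Let $p=\int|\psi|^4dx'$. The virial identity for the weight frozen at time $t$ reads
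$$\int a\,\partial_t^2m=\int a''(4e-p)+\int a'''m'.$$
The two-dimensional Gagliardo–Nirenberg inequality gives $p\lesssim m\int|\nabla_{x'}\psi|^2dx'$. Hence $\int(2-a'')p\lesssim\theta_1\|\nabla\psi\|_2^2$. Summing over $j$, we get $\sum_j\int a_j\partial_t^2m_j\le R$.

Consequently $\mathcal V(t)=\sum_j\mathcal V(m_j(t))$ is Lipschitz and satisfies, locally uniformly in $t$,
$$\mathcal V(t+s)\le\mathcal V(t)+sJ(t)+\tfrac12s^2R(t)+O(|s|^3).$$
So $\mathcal V$ minus a second primitive of $\bar R$ is concave, with supergradient $J$ minus the corresponding first primitive. Both conclusions follow. ∎

## 2.6 Blow-up

Write $\gamma(v)=\|\nabla v\|_2^2-\|\nabla\phi\|_2^2$.

**Proposition 2.6.** *For every $B$ there is $s_1<s_0$ with the following property. Let $\psi_n$ be $H^1$ solutions. Let $w_n$ be Schwartz solutions of the free equation with $\|w_n\|_{H^1}\le B$ and*
$$\sup_{t\ge s_1}\Big(\|w_n\|_{W^{2,\infty}}+\max_j\sup_{x_j}\int\big(|w_n|^2+|\nabla w_n|^2\big)\,dx'\Big)\to0.\tag{2.13}$$
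*If $\psi_n-w_n\to U^+$ in $C([s_1,s_0];H^1)$, then $\psi_n$ blows up in finite positive time for large $n$.*

*Proof.* We shall fix an absolute constant $L$, then $\theta_1$ depending on $B$, then $s_1$, and then a time $T$. Suppose that, along a subsequence, $\psi_n$ exists on $[s_1,T+1]$. By continuous dependence we may take $\psi_n$ Schwartz. We drop the index $n$ and put $v=\psi-w$. Terms $o(1)$ tend to zero as $n\to\infty$, uniformly on $[s_1,T]$.

*Step 1: almost conservation.* We have $8\|\nabla\psi\|_2^2-6\|\psi\|_4^4=24E(\psi)-4\|\nabla\psi\|_2^2$. So $R\le C_B-\|\nabla\psi\|_2^2$ for large $L$ and small $\theta_1$, and
$$J(t)\le J(s_1)+C_B(t-s_1)-\int_{s_1}^t\|\nabla\psi\|_2^2.$$
Integrate over $T\le t\le T+1$ and use the bound on $\int J$. This shows that $\int_{s_1}^T\|\nabla\psi\|_2^2$ is bounded uniformly in $n$.

If $w'$ is $w$ or one of its derivatives of order at most two, then
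$$\Big|\frac d{dt}\int\psi\,\overline{w'}\Big|\le\|\psi\|_3^3\|w'\|_\infty\le o(1)(1+\|\nabla\psi\|_2^2).$$
Hence $M(v)$, $P(v)$ and $\|\nabla v\|_2^2-\|\nabla\psi\|_2^2$ vary by $o(1)$. Also $\|\psi\|_4^4-\|v\|_4^4=o(1)(1+\|\nabla v\|_2^2)$. Comparing with $U^+(s_1)$, we obtain
$$M(v)=M(\phi)+o(1),\qquad P(v)=o(1),\qquad E(v)=E(\phi)+o(1)(1+\|\nabla v\|_2^2).\tag{2.14}$$

*Step 2: distance to the solitons.* Whenever $\gamma=\gamma(v)\ge0$, we can write $v=h(\phi+r)$ with
$$\|r\|_{H^1}^2\lesssim\min(\gamma,\gamma^2)+o(1),\tag{2.15}$$
with an absolute constant. This is trivial if $\gamma$ is bounded below.

For small $\gamma$, (F3) and (2.14) let us take $r$ small and orthogonal to $i\phi$ and $\partial_j\phi$. Expanding $E+M/2$ and using coercivity gives $\|r\|_{H^1}^2\lesssim\langle r,\Delta\phi\rangle^2+o(1)$. Since $\gamma=-2\langle r,\Delta\phi\rangle+\|\nabla r\|_2^2$, (2.15) follows.

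*Step 3: the sign of $R$.* By (2.13) and $|\Omega_j|\le M/\theta_0$, the $H^1$ norm of $w$ on $\{x_j\in\Omega_j\}$ is $o(1)$. So the first two terms of (2.10) are at most
$$24E(v)-4\|\nabla v\|_2^2+o(1)(1+\gamma)=-4\gamma+o(1)(1+\gamma).$$

For the last term, write $\psi=h\phi+hr+w$. Since $|\nabla\phi|\lesssim\phi$, we have $e_j[h\phi]\lesssim m_j[h\phi]$. On $\{m_j[\psi]\le\theta_1\}$, the triangle inequality gives
$$m_j[h\phi]\lesssim\min(m_j[h\phi],\theta_1)+m_j[hr]+m_j[w].$$
Exponential decay gives $\int\min(m_j[\phi],\theta_1)\lesssim\theta_1^{3/4}$. By (2.15), therefore,
$$R\le-4\gamma+\frac CL(\gamma+\theta_1^{3/4})+(C_B\theta_1+o(1))(1+\gamma).$$
Fix $L$ large and set $\eta=\theta_1^{2/3}$. For small $\theta_1$ and large $n$,
$$R\le-\gamma\quad\text{whenever }\gamma\ge\eta.\tag{2.16}$$

*Step 4: the size of $J$ near the solitons.* Suppose $0\le\gamma\le3\eta$, so that $\|r\|_{H^1}\lesssim\eta$ for large $n$. Replacing $\psi$ by $v$ changes $J$ by $o(1)$. Let $y$ be the translation in $h$, and split $a_j'=a_j'(y_j)+(a_j'-a_j'(y_j))$.

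The constant part contributes $2a_j'(y_j)P_j(v)=o(1)$. The other part is bounded both by $C|x_j-y_j|$ and by $2M/\theta_0$. Use the first bound for the terms linear in $r$ and the second for the quadratic term. The real function $\phi$ itself carries no current. Thus
$$|J|\lesssim\eta+\eta^2M/\theta_0+o(1)\le C_B\theta_1^{1/3}.\tag{2.17}$$

*Step 5: no return.* Let $c_0=\int_{s_0-1}^{s_0}\gamma(U^+)\,ds>0$. Take $\theta_1$ so small that $C_B\theta_1^{1/3}<c_0/4$ and $\gamma(U^+)>2\eta$ on $[s_0-1,s_0]$. Let $s_1$ be the last time before $s_0$ at which $\gamma(U^+)=2\eta$.

By (2.17) at $s_1$ and (2.16) on $[s_1,s_0]$, we have $J(s_0)\le-c_0/2$ for large $n$. This inequality persists as long as $\gamma\ge\eta$. By (2.17), $\gamma$ can then never reach $\eta$. Hence $J\le-c_0/2$ on $[s_0,T]$, and
$$(T-s_0)c_0/2\le M^3/\theta_0^2.$$
This is false for a suitable $T$ depending only on $B$. ∎

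*Proof of Theorem 1.1, part 4.* Let $\psi_n(0)\to\psi_0$ in $H^1$ with $G(\psi_n(0))>0$, and recall (2.9). By Proposition 2.1, (1.1) holds in $H^1$ for $\psi$. Hence
$$M(\psi)=M(\phi)+M(\psi_+),\qquad E(\psi)=E(\phi)+\tfrac12\|\nabla\psi_+\|_2^2.$$
The same proposition bounds $\psi_n$ in $H^1$ on $[t_n,T_n+s_0]$. On this interval, for Schwartz $\chi$,
$$\Big|\frac d{dt}\langle\psi_n,e^{it\Delta}\chi\rangle\Big|\le\|\psi_n\|_3^3\|e^{it\Delta}\chi\|_\infty\lesssim t^{-3/2}.$$
Since $e^{-it_n\Delta}\psi_n(t_n)\rightharpoonup\psi_+$, it follows that $e^{-it_n'\Delta}\psi_n(t_n')\rightharpoonup\psi_+$ in $H^1$ for any $t_n'$ in the interval.

Take $s_1$ from Proposition 2.6 with $B=\|\psi_+\|_{H^1}+1$. Let $t_n'=T_n+s_n'$, where $s_n'\in[s_1,s_0]$ and $s_n'\to s$. Set
$$v_n=h_n^{-1}\big(\psi_n(t_n')-e^{it_n'\Delta}\psi_+\big).$$
The weak convergence above and $\|e^{it\Delta}\psi_+\|_4\to0$ give $M(v_n)\to M(\phi)$ and $E(v_n)\to E(\phi)$. By (2.9), $v_n\rightharpoonup U^+(s)$, which has exactly this mass and energy. So the convergence is strong in $L^2$, then in $L^4$, and then in $H^1$.

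Finally, set $w_n(s)=h_n^{-1}e^{i(T_n+s)\Delta}\chi_n$, where the Schwartz functions $\chi_n$ tend to $\psi_+$ in $H^1$. If they do so slowly enough, (2.13) follows from the dispersive estimates in three dimensions and in the single variable $x_j$. Proposition 2.6 applies to $h_n^{-1}\psi_n(T_n+\cdot)$, so $\psi_n$ blows up for large $n$. ∎

*Proof of Theorem 1.2.* For $\psi\ne0$, a boost and a rescaling give $P(\psi)=0$, $M(\psi)=M(\phi)$ and $E(\psi)<E(\phi)+C\epsilon$. By Theorem 1.1 with $\psi_0=\phi$, the conclusion holds if $\psi$ ever enters a certain $H^1$ neighborhood of $\mathcal O$. Suppose it does not.

Then $|\gamma(\psi(t))|\ge c$ for a constant $c>0$ independent of small $\epsilon$. Indeed, if $|\gamma|$ is small, the energy bound and the sharp Gagliardo–Nirenberg inequality force $\|\psi\|_4$ to be close to $\|\phi\|_4$, and (F3) applies. In particular, $\gamma$ has constant sign.

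If $\gamma\le-c$, the solution is global. The sharp Gagliardo–Nirenberg inequality verifies (F4), so it scatters.

If $\gamma\ge c$, suppose that $\psi$ is global, and approximate it on $[0,T]$ by Schwartz solutions. For small $\epsilon$ and $\theta_1$ and large $L$,
$$R\le C\epsilon-4\gamma+C(\theta_1+L^{-1})(\gamma+1)\le-c.$$
Thus $J(t)\le J(0)-ct$, with $J(0)$ bounded independently of $T$. For large $T$ this contradicts the bound on $\int_0^TJ$. ∎

## 2.7 Failure of analyticity

*Proof of Theorem 1.3.* We compute the second differential of $g$ at $0$. Analyticity would force its kernel to decay exponentially off the diagonal, and we test this on two colliding wave packets.

*Step 1: the second differential.* Near $\phi$, the graph of $g$ is invariant under $e^{-it}\Upsilon_t$. To first order this gives $Dg(0)e^{tA}z=e^{\sigma t}Dg(0)z$, so $Dg(0)=0$ by Lemma 1.5.

Let $\mathcal Q$ be the quadratic part of $g$, and set $\mathsf q(r)=\ell_+(i\phi(2|r|^2+r^2))$. To second order,
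$$e^{\sigma t}\mathcal Q(z)+\int_0^te^{\sigma(t-s)}\mathsf q(e^{sA}z)\,ds=\mathcal Q(e^{tA}z).$$
The right-hand side grows polynomially. Hence
$$\mathcal Q(z)=-\int_0^\infty e^{-\sigma t}\mathsf q(e^{tA}z)\,dt.\tag{2.18}$$
Let $H$ be the Hermitian form with $H(f,f)=\frac12[\mathcal Q(\Pi f)+\mathcal Q(\Pi if)]$.

*Step 2: a consequence of analyticity.* By Galilean invariance, the small number $\lambda$ for which $e^{i\xi\cdot x}\phi+f+\lambda e^{i\xi\cdot x}Y_+\in\mathcal N$ is
$$\lambda=g(\Pi e^{-i\xi\cdot x}f)-\ell_+(e^{-i\xi\cdot x}f).$$
By exponential decay, $e^{i\xi\cdot x}\phi$ and $e^{i\xi\cdot x}Y_+$ are analytic in $\xi$ with values in $H^1$. Suppose $\mathcal N\cap H^1$ is analytic near $\phi$. Then $\lambda$ is analytic in $(\xi,f)$ by the implicit function theorem.

Therefore $s\mapsto H(e^{-isx_1}\cdot,e^{-isx_1}\cdot)$ extends holomorphically to a disc $|s|<2\kappa$, with values in bounded sesquilinear forms on $H^1$. For compactly supported $f$ and $f'$, the extension is $H(e^{-isx_1}f,e^{-i\bar sx_1}f')$. Taking $s=i\kappa$ gives
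$$|H(f,f')|\lesssim\|e^{-\kappa x_1}f\|_{H^1}\|e^{\kappa x_1}f'\|_{H^1}.\tag{2.19}$$

*Step 3: two wave packets.* For real $\varrho$ we have $\ell_+(i\phi\varrho)=\int\varphi\varrho$, where $\varphi$ is a nonzero multiple of $\phi\operatorname{Re}Y_+$. Here $\operatorname{Re}Y_+\not\equiv0$, because $A$ maps imaginary functions to real ones. So $\hat\varphi$ is radial, analytic and not identically zero. Fix $K$ with
$$4\kappa K>\sigma+3,\qquad\hat\varphi(2K,0,0)\ne0.$$

Take a nonzero $\chi\in C_c^\infty$ with $\chi\ge0$. For large $N$, set
$$T=\log N,\qquad\xi_\pm=(\mp K,N,0),\qquad f_\pm=e^{i\xi_\pm\cdot x}\chi(x+2T\xi_\pm).$$
Since $f_\pm$ is supported near $x_1=\pm2KT$, (2.19) gives $|H(f_+,f_-)|\lesssim N^{2-4\kappa K}$.

With $\chi_t=e^{it\Delta}\chi$, we have
$$e^{it\Delta}f_\pm=e^{i\xi_\pm\cdot x-it|\xi_\pm|^2}\chi_t(x-2(t-T)\xi_\pm),\qquad|\chi_t(x)|\lesssim_m\langle t\rangle^{-3/2}\langle x/\langle t\rangle\rangle^{-m}.$$
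Let $f$ be any bounded linear combination of $f_\pm$. Then
$$a(t):=\|\phi\,e^{it\Delta}f\|_2\lesssim_m\langle N(t-T)/\langle t\rangle\rangle^{-m}.$$
Thus $a=O(N^{-\infty})$ for $|t-T|\ge1$, and $\int_{T-1}^{T+1}a\lesssim T/N$. Also $\ell_+(e^{tA_0}f)=O(N^{-\infty})$ uniformly in $t$, since $f$ is concentrated at frequency $N$.

By formula (3.1) below, $u(t)=e^{tA}\Pi f-e^{tA_0}f$ satisfies $\|u(t)\|_2=O(N^{-\infty})$ for $t\le T-1$, and $\|u(t)\|_2\lesssim\langle t\rangle^2T/N$ for all $t\ge0$. Replacing $e^{tA}\Pi f$ by $e^{tA_0}f$ in (2.18) therefore costs at most
$$C\int_0^\infty e^{-\sigma t}\big(a\|u\|_2+\|u\|_2^2\big)\,dt\lesssim N^{-2-\sigma}T^6.$$
Since $\mathsf q(r)+\mathsf q(ir)=4\int\varphi|r|^2$, polarization gives
$$\begin{aligned}H(f_+,f_-)={}&-2\int_{T-1}^{T+1}\!\!\int e^{-\sigma t}\varphi(x)e^{-2iKx_1}\chi_t(x-2(t-T)\xi_+)\,\overline{\chi_t(x-2(t-T)\xi_-)}\,dx\,dt\\&+O(N^{-2-\sigma}T^6).\end{aligned}$$

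Substitute $t=T+Ts/N$ and use
$$\chi_t(x)=(4\pi it)^{-3/2}e^{i|x|^2/4t}\,(e^{i|y|^2/4t}\chi)^\wedge(x/2t).$$
For fixed $x$ and $s$, the two quadratic phases differ by $O(1/N)$. So $(4\pi T)^3$ times the product of the two factors $\chi_t$ tends to $|\hat\chi(0,-s,0)|^2$. By dominated convergence,
$$H(f_+,f_-)=-N^{-1-\sigma}T^{-2}\big(c\,\hat\varphi(2K,0,0)+o(1)\big),\qquad c>0.$$
This contradicts the upper bound $N^{2-4\kappa K}$. ∎

The conclusion also covers the manifold of [3, 4]. By Step 3 of Proposition 2.2 in the norm $D_0$, a smooth hypersurface of $\dot H^{1/2}$ through $\phi$ consisting of $\epsilon$-close solutions is locally a graph over $\ker\ell_+$, and this graph agrees with $g$ on $H^1$. Hence it cannot be analytic.

# 3. Linear estimates

*Proof of Proposition 1.4.* Let $\rho=\langle x\rangle^{-2}$. Write
$$\tilde A=A\Pi_c-\Pi_d=A_0+\rho B\rho,\qquad\rho B\rho=V-(A+1)\Pi_d,$$
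where $B$ is bounded on $L^2$.

Let $U_\beta(t,s)$ be the propagator of $A_0+i\beta_0+\beta'\cdot\nabla$. It is the free propagator composed with a translation and a phase, so it obeys the Strichartz estimates. Let $\mathcal K_\beta$ and $\tilde{\mathcal K}$ be the Volterra operators on $L^2_tL^2_x$ with kernels $\rho U_\beta(t,s)\rho$ and $\rho e^{(t-s)\tilde A}\rho$. By the free dispersive estimate and (1.5), both kernels have norm $O(\langle t-s\rangle^{-3/2})$.

Duhamel's formula gives $\tilde{\mathcal K}=\mathcal K_0+\mathcal K_0B\tilde{\mathcal K}=\mathcal K_0+\tilde{\mathcal K}B\mathcal K_0$. Hence $I-\mathcal K_0B$ has the bounded inverse $I+\tilde{\mathcal K}B$.

For fixed $t-s>0$, the explicit free kernel shows that $\rho(U_\beta-U_0)(t,s)\rho\to0$ in Hilbert–Schmidt norm as $c\to0$, uniformly in $\beta$ and $s$. By dominated convergence and Young's inequality, $\|\mathcal K_\beta-\mathcal K_0\|\to0$. Thus $I-\mathcal K_\beta B$ is invertible for small $c$, uniformly in $T$.

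Now write
$$r=r_0+\int_0^tU_\beta(t,s)\rho B\rho\,r(s)\,ds,$$
where $r_0$ is the evolution under $U_\beta$ with data $r(0)$ and forcing $F+(A+1)\Pi_dr$. The Strichartz estimates bound $\|r_0\|_S$ by the right-hand side of the proposition. Since $\rho r=(I-\mathcal K_\beta B)^{-1}\rho r_0$ and $\rho\in L^3$,
$$\|\rho B\rho r\|_{L^2L^{6/5}}\lesssim\|\rho r\|_{L^2L^2}\lesssim\|r_0\|_{L^2L^6}.$$
One more application of the Strichartz estimates finishes the proof. ∎

*Proof of Lemma 1.5.* By Duhamel's formula,
$$r(t):=e^{tA}\Pi f=\Pi e^{tA_0}f+\int_0^te^{(t-s)A}\Pi Ve^{sA_0}f\,ds.\tag{3.1}$$
By (F1), $\|e^{tA}\Pi\|_{2\to2}\lesssim\langle t\rangle$. So the integral has $L^2$ norm at most $C\langle t\rangle^2\|f\|_{D_0}$, and
$$\|Vr(t)\|_{4/3}\lesssim\|e^{it\Delta}f\|_4+\langle t\rangle^2\|f\|_{D_0}.$$
On $[0,t]$, the norms of $Vr$ in $L^{8/3}L^{4/3}$ and $L^{8/5}L^{4/3}$ are therefore $O(\langle t\rangle^3\|f\|_{D_0})$. Apply (1.4) to $\partial_tr=A_0r+Vr$. ∎
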